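# Distribution-Free Inference for Linear Functions of Principal Components: Small Eigen-Gaps and a Sharp Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study linear functions of an eigenvector of a covariance matrix when the dimension may be comparable to the sample size $n$ and the distribution is unknown. We assume only that one-dimensional marginals have slightly more than four moments. Bias corrections derived for Gaussian data can be inconsistent in this setting. We construct a polynomial-time estimator that attains the Gaussian minimax rate, without logarithmic factors, whenever the relative eigen-gap is much larger than $n^{-1/2}$ and a certain integral operator has norm $\rho<1$. Under nondegeneracy conditions, the estimator is asymptotically normal and yields data-driven confidence intervals, and no estimator attains this rate when $\rho>1$. For Gaussian data, $\rho=1$ is the Baik–Ben Arous–Péché threshold. With more than six moments and effective rank $O(n)$, the estimator attains the local minimax risk including its constant. This risk is a series whose first term is the classical efficiency bound.

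## 1 Introduction

Let $x_1,\dots,x_n\in\mathbb R^p$ be independent samples, and let $u_l$ be the $l$-th eigenvector of their covariance matrix. Many questions about a principal component concern one number $a^\top u_l$, such as a loading or a contrast between loadings. In high dimension the sample eigenvector gives a biased estimate of this number.

Li, Cai, Poor and Chen (2021) showed how to remove the bias for Gaussian samples with a spiked covariance, even when the eigen-gap is far below the spectral norm of the sampling error. Their estimator is minimax optimal up to logarithms when the rank and condition number are bounded. They left open non-Gaussian or heteroscedastic data, and the construction of confidence intervals. This paper treats both questions for principal component analysis (PCA), with no structural model for the distribution. There are two difficulties.

- *The bias depends on the distribution.* Corrections from random matrix theory rely on independent coordinates, or on concentration of quadratic forms. Mixtures and heteroscedastic samples need not have either property.
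- *First-order efficiency theory is insufficient.* When $p\asymp n$, every order of the perturbation expansion contributes to the variance at the same scale.

**Main contributions.**

1. We give one estimator that works for all distributions satisfying a moment condition, with arbitrary dependence between coordinates and an arbitrary bulk spectrum. It allows $p\asymp n$ and every relative eigen-gap much larger than $n^{-1/2}$. It comes with confidence intervals (Theorem 1).
2. We determine the local minimax risk around such a distribution, with its constant, and show that the estimator attains it. The eigen-gap may tend to zero (Theorem 2).
3. We identify the threshold at which the parametric rate is lost. It depends on the distribution through the norm of an explicit integral operator (Corollary 1).

**Organization.** Section 2 sets up the problem and Section 3 states the results. Section 4 reviews earlier work. Section 5 proves the theorems from four lemmas, which are proved in the appendix. Section 6 lists the limitations.

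**Notation.** All limits are as $n\to\infty$. Implicit constants depend only on the constants in the assumptions and on integers declared fixed. We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_{\rm F}$ for the Frobenius norm, and $\|\cdot\|_t$ for the $L^t$ norm of a random variable. Also $\|v\|_W^2=v^*Wv$ and $(n)_k=n!/(n-k)!$. The symbol $\oint$ includes the factor $1/(2\pi i)$.

## 2 Problem formulation

### 2.1 Model and assumptions

We observe i.i.d. vectors $x_1,\dots,x_n$ with law $P$ on $\mathbb R^p$. Let
$$\Sigma=\mathbb E\,xx^\top=\sum_{k=1}^p\lambda_ku_ku_k^\top,\qquad \lambda_1\ge\dots\ge\lambda_p,\qquad \xi_i=x_ix_i^\top-\Sigma .$$
Fix integers $1\le l\le r$. The dimension $p>r$, the law $P$ and two unit vectors $a,b$ may depend on $n$. Put $a_k=a^\top u_k$ and $b_k=b^\top u_k$. The target is
$$\theta=a_lb_l ,$$
which does not depend on the sign of $u_l$. The choice $b=a$ recovers $a^\top u_l$ up to sign.

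Let $U=[u_1,\dots,u_r]$ and $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_r)$, and define
$$\Delta_l=\min_{k\ne l}|\lambda_k-\lambda_l|,\qquad \delta=\frac{\lambda_l}{\Delta_l\sqrt n},\qquad R(z)=(z-\Sigma)^{-1},\qquad R_\perp(z)=\sum_{k>r}\frac{u_ku_k^\top}{z-\lambda_k}.$$
For $z>\lambda_{r+1}$, define an operator on $L^2(P)$ and its norm by
$$(T_z\varphi)(x)=\frac1n\,\mathbb E_{x'}\big[(x^\top R_\perp(z)x')^2\varphi(x')\big],\qquad \rho(z)=\|T_z\| .$$

Below, $q>4$, $L$, $\kappa$, $C_0$ and $c_0\in(0,1)$ are constants.

**Assumption 1.** $\|v^\top x\|_q\le L\|v\|_\Sigma$ for all $v\in\mathbb R^p$.

**Assumption 2.** $p\le n^{C_0}$, $\ 0<\lambda_1\le\kappa\lambda_r$, $\ \lambda_{r+1}\le(1-c_0)\lambda_r$, and $\delta\to0$.

**Assumption 3.** $\rho(\lambda_r)\le1-c_0$.

The leading eigenvalues other than $\lambda_l$ may coincide with one another.

### 2.2 The variance series

Let
$$h=\sum_{k\ne l}\frac{a_kb_l+a_lb_k}{\lambda_l-\lambda_k}\,u_k .$$
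For symmetric matrices $H_1,\dots,H_k$, put $\Pi_k(z)=H_1R_\perp(z)H_2\cdots R_\perp(z)H_k$ and
$$\psi_k(H_1,\dots,H_k)=h^\top\Pi_k(\lambda_l)u_l+\theta\,u_l^\top\Pi_k'(\lambda_l)u_l .$$
Let $\psi_k^{\rm sym}$ be the sum of $\psi_k$ over the $k!$ orderings of its arguments. Define
$$v_k=\frac{\mathbb E\,\psi_k^{\rm sym}(\xi_1,\dots,\xi_k)^2}{k!\,n^k},\qquad s^2=\sum_{1\le k\le\log n}v_k .$$
The first term, $v_1=n^{-1}\operatorname{Var}\big((h^\top x)(u_l^\top x)\big)$, is the classical efficiency bound.

The first- and second-order errors have sizes $\omega$ and $\omega_2$, where
$$e_a=\frac1{\sqrt n}\Big(1+\sum_{k\le r,\,k\ne l}\frac{\lambda_l|a_k|}{|\lambda_l-\lambda_k|}\Big),\qquad \omega=|a_l|e_b+|b_l|e_a,\qquad \omega_2=(e_a+\delta|a_l|)(e_b+\delta|b_l|),$$
and $e_b$ is defined like $e_a$. We have $n^{-1/2}\le\delta$, $\ \omega\lesssim\delta$, and $\delta\omega\le\omega_2\lesssim\delta^2$.

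## 3 Main results

### 3.1 Estimation and inference

The estimator combines unbiased estimation of polynomials with a polynomial filter.

*Unbiased estimation.* Let $\widehat\Sigma_I=|I|^{-1}\sum_{i\in I}x_ix_i^\top$, and let $\widehat\Sigma$ be this matrix for the full sample. For a polynomial $\Psi$ of degree at most $m$ in the entries of a symmetric matrix, set
$$\mathcal U\Psi=\sum_{j=1}^m\frac{(-1)^{m-j}j^m}{j!\,(m-j)!}\ \operatorname*{avg}_{|I|=j\lfloor n/m\rfloor}\Psi(\widehat\Sigma_I). \tag{3.1}$$
This jackknife is the U-statistic for $\Psi(\Sigma)$.

*The filter.* Let $\eta>0$ be small in terms of $(c_0,r)$, and let $C_1$ be large in terms of $(C_0,r)$. Let $\mathbb D_0$ be the closed unit disc and $\mathbb D_1$ the closed disc with diameter $[1+\eta,4\kappa]$. By Runge's theorem, some real polynomial $f_0$ is within $1/10$ of $\mathbf 1_{\mathbb D_1}$ on $\mathbb D_0\cup\mathbb D_1$. With $j=\lceil C_1\log_2n\rceil$, let
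$$f=\sum_{i>j}\binom{2j+1}{i}f_0^{\,i}(1-f_0)^{2j+1-i}.$$
Then $\deg f=O(\log n)$, and $|f-\mathbf 1_{\mathbb D_1}|\le(0.44)^j\le n^{-C_1}$ on both discs.

For $\tau>0$ and symmetric $S$, define
$$t_i(S)=\operatorname{tr}\big(S^if(S/\tau)\big),\qquad \mu_i(S)=a^\top S^if(S/\tau)b .$$
Let $\chi_S(z)$ be the monic polynomial of degree $r$ whose roots have power sums $t_1(S),\dots,t_r(S)$. Let $N_S(z)$ be the polynomial part of $\chi_S(z)\sum_{i=0}^{r-1}\mu_i(S)z^{-i-1}$. The coefficients of $\chi_S$ and $N_S$, and their pairwise products, are polynomials in $S$ of degree at most $m=2r(\deg f+1)$.

*The procedure.*

1. Consider the points $\tau\in(1+\eta)^{\mathbb Z}$ between $n^{-C_0-4}\operatorname{tr}\widehat\Sigma$ and $2\operatorname{tr}\widehat\Sigma$ at which $\mathcal Ut_0>r-\frac12$. Use the $(4r+1)$-th largest.
2. Compute $\hat\chi=\mathcal U\chi$ and $\hat N=\mathcal UN$ coefficientwise. Let $\hat\lambda$ be the $l$-th largest real part of a root of $\hat\chi$. Output
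$$\hat\theta=\hat N(\hat\lambda)/\hat\chi'(\hat\lambda),\quad\text{truncated to }[-2,2].$$
3. Output $\hat s^2=-\mathcal U(\ell^2)$, where
$$\ell(S)=\frac{N_S(\hat\lambda)-\hat\theta\chi_S'(\hat\lambda)-\hat\gamma\chi_S(\hat\lambda)}{\hat\chi'(\hat\lambda)},\qquad \hat\gamma=\frac{\hat N'(\hat\lambda)-\hat\theta\hat\chi''(\hat\lambda)}{\hat\chi'(\hat\lambda)} .$$
Quantities with hats are held fixed when $\mathcal U$ is applied.

If a step is undefined, output zero.

**Theorem 1.** *Under Assumptions 1–3, $s\lesssim\omega$ and the following hold.*

*(a) $\hat\theta-\theta=O_{\mathbb P}(\omega+\omega_2)$ and $\mathbb E(\hat\theta-\theta)^2=s^2+o(\delta^2)$. If $b=a$, then*
$$\Big|\sqrt{\hat\theta\vee0}-|a^\top u_l|\Big|=O_{\mathbb P}\big(e_a+\delta^2|a_l|\big). \tag{3.2}$$

*(b) If $s\gtrsim\omega$ and $\omega_2=o(\omega)$, then $(\hat\theta-\theta)/s\Rightarrow\mathcal N(0,1)$ and $\hat s^2/s^2\to1$ in probability. Hence $\hat\theta\pm z_{1-\alpha/2}\hat s$ has asymptotic coverage $1-\alpha$.*

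*(c) The same conclusions hold for a randomized version that uses $n^{O(1)}$ arithmetic operations.*

**Implications.**

- *Rate and eigen-gap.* Consider the Gaussian spiked model with noise variance of order $\lambda_l$ and $|a_l|$ bounded away from one. There (3.2) matches the lower bound of Li et al. (2021, Theorem 4) up to a constant factor. That bound also shows that the condition $\delta\to0$ cannot be dropped.
- *Confidence intervals.* For $b=a$, the condition $\omega_2=o(\omega)$ means that $e_a=o(|a_l|)$ and $\delta^2|a_l|=o(e_a)$. If $|b_l|\asymp1$, only the second condition is needed, so one can test $a^\top u_l=0$.
- *The threshold.* For Gaussian $P$, formula (A.1) below gives $T_{\lambda_l}=\rho_0\,\mathbf 1\otimes\mathbf 1+o(1)$, where
$$\rho_0=\frac1n\sum_{k>r}\frac{\lambda_k^2}{(\lambda_l-\lambda_k)^2}.$$
The condition $\rho_0<1$ is the usual one for a spike to separate from the bulk (Baik et al., 2005; Bai and Yao, 2012). Multiplying $x$ by an independent scalar $\zeta$ with $\mathbb E\zeta^2=1$ preserves $\Sigma$ and multiplies $\rho$ by $\mathbb E\zeta^4$.
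- *The variance.* Suppose $\theta\Delta_l/\lambda_l\to0$, as holds whenever the relative gap vanishes. Put $\alpha=h^\top x$, $\beta=u_l^\top x$ and $T=T_{\lambda_l}$. Lemmas 2 and 3 give
$$ns^2=\langle\alpha^2,(I-T)^{-1}\beta^2\rangle+\langle\alpha\beta,T(I-T)^{-1}\alpha\beta\rangle+o(n\delta^2).$$
For Gaussian data this says $s^2=v_1/(1-\rho_0)+o(\delta^2)$.

**Failure of the Gaussian correction.** Take $p=n/2$ and a unit vector $u$. With probability $1/2$, let $x=\pm\sqrt{20}\,u$ with a random sign. Otherwise let $x\sim\mathcal N(0,2(I-uu^\top))$. This law is sub-Gaussian, has covariance $I+9uu^\top$, and satisfies Assumptions 1–3 with $r=1$.

The sample covariance is block diagonal, and its leading eigenvector is exactly $\pm u$ with probability tending to one. The estimator of Li et al. multiplies this vector by a factor that stays bounded away from one, so it is inconsistent. The uncorrected estimator is inconsistent for the Gaussian law with the same covariance (Paul, 2007). Theorem 1(a) covers both laws.

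### 3.2 Minimax lower bounds and optimality

We first define a small neighborhood of $P$. For $B\succeq0$ with $\operatorname{tr}(B\Sigma)\le\varepsilon$, let
$$\frac{dP_B}{dP}(x)=1+x^\top Bx-\operatorname{tr}(B\Sigma).$$
For $S$ near $\Sigma$, let $\mathsf P_S$ project onto its leading $r$ eigenvectors. Put $U_S=\mathsf P_SU(U^\top\mathsf P_SU)^{-1/2}$ and $\Lambda(S)=U_S^\top SU_S$. The eigenvalues of $\Lambda(S)$ are the leading $r$ eigenvalues of $S$.

Let $\mathcal M(\varepsilon)$ consist of the laws $Q$ of $Ax$, where $x\sim P_B$ and $A=I+U\Theta U^\top$ with $\Theta$ symmetric and $\|\Theta\|\le\varepsilon$, subject to
$$\|\Lambda(\Sigma_Q)-\Lambda\|\le\sqrt\delta\,\Delta_l . \tag{3.3}$$
This constraint preserves the eigen-gap. Define
$$\mathcal R(\varepsilon)=\inf_{\tilde\theta}\sup_{Q\in\mathcal M(\varepsilon)}\mathbb E_Q\big(\tilde\theta-\theta(Q)\big)^2 .$$
The infimum is over all estimators, including those that know $P$.

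**Theorem 2.** *Suppose that Assumptions 1 and 2 hold, that $\operatorname{tr}\Sigma\le C_0n\lambda_r$, and that $\varepsilon\to0$.*

*(a) For every fixed $K$ with $\sqrt n\,\varepsilon^K\to\infty$,*
$$\mathcal R(\varepsilon)\ge v_1+\dots+v_K-o(\delta^2).$$

*(b) Suppose also that $q>6$, that Assumption 3 holds, and that $\varepsilon=n^{-o(1)}$. Construct $\hat\theta$ with $(c_0/2,2\kappa)$ in place of $(c_0,\kappa)$. Then*
$$\mathcal R(\varepsilon)=s^2+o(\delta^2),\qquad \sup_{Q\in\mathcal M(\varepsilon)}\mathbb E_Q\big(\hat\theta-\theta(Q)\big)^2=s^2+o(\delta^2).$$

Thus $\hat\theta$ attains the exact minimax constant whenever $s\asymp\delta$. Part (a) does not use Assumption 3, so it also applies on the other side of the threshold.

**Corollary 1.** *In the setting of Theorem 2(a), let $\varepsilon=n^{-o(1)}$ and $\theta\Delta_l/\lambda_l\to0$. Suppose that $\Delta_l(h^\top x)(u_l^\top x)/\lambda_l$ is bounded away from zero in probability. If $\rho(\lambda_l)\ge1+c_0$, then $\mathcal R(\varepsilon)/\delta^2\to\infty$.*

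If $\lambda_l/\lambda_r\to1$, for example if $l=r$, then $\rho(\lambda_l)-\rho(\lambda_r)\to0$. In that case Theorem 2(b) and Corollary 1 place the threshold exactly at $\rho=1$.

**Comparison with past works.**

- Li et al. (2021) assume Gaussian spiked data and lose logarithmic factors in both the gap and the error. Their conditions force $p=o(n)$ when the spikes and the noise variance are comparable. They do allow $r$ and $\kappa$ to grow.
- Agterberg (2023) gives confidence intervals in the same Gaussian model, with length optimal up to constants.
- Koltchinskii, Löffler and Nickl (2020) attain the variance $v_1$ for general Gaussian covariances. They require effective rank $o(n)$ and a gap of order $\|\Sigma\|$.
- Mestre (2008) and Bao et al. (2022) work with $p\asymp n$, for linear images of vectors with independent entries. Wang, Yang and Han (2026) treat elliptical laws.

## 4 Related works

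The bias of empirical spectral projectors was analyzed by Koltchinskii and Lounici (2016). For matrix denoising with heteroscedastic noise, Cheng, Wei and Chen (2021) handle small gaps when the noise is asymmetric. Liu, Wang and Wang (2026) study the bias caused by heterogeneous noise.

Estimating a polynomial approximation without bias is a standard device (Lepski et al., 1999; Cai and Low, 2011). Kong and Valiant (2017) used U-statistics of this type for covariance spectra. Chen, Liu and Mukherjee (2024) used moment methods for regression functionals in proportional dimension. The forms $\psi_k$ are the leading parts of higher-order influence functions, whose connection with Bhattacharyya bounds for unbiased estimators appears in Robins et al. (2008). Related corrections were developed by Zhou, Li and Zhang (2021) and by Chang and Kuchibhotla (2026). The latter obtain asymptotic normality under moment conditions for precision matrix and regression functionals when $p\log^2n=o(n)$.

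Several proof devices are also borrowed. The random blocking in Lemma 1 is a form of color coding (Alon et al., 1995), which Hopkins and Steurer (2017) used for statistical estimation. The recursion in Lemma 2 is modeled on norm bounds for bosonic creation operators. Our lower bound follows Hodges and Lehmann (1951) in applying an information inequality to a biased estimator. We add a random perturbation under which the relevant higher derivatives of any small bias nearly average to zero.

## 5 Analysis

Rescale so that $\lambda_r=1$. This only shifts the grid in the procedure, and the position of the grid plays no role. Write $\nu=n^{-1/2}$.

In both theorems $\|\Sigma\|_{\rm F}^2\lesssim n$. This follows either from $\|\Sigma R_\perp(1)\|_{\rm F}^2=n\langle\mathbf 1,T_1\mathbf 1\rangle$ or from the trace bound. Consequently $\|\Sigma^{1/2}G\Sigma^{1/2}\|_{\rm F}\lesssim\sqrt n\|G\|$ for every matrix $G$.

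Assumption 1 and Minkowski's inequality give $\|x^\top Gx'\|_q\le L^2\|\Sigma^{1/2}G\Sigma^{1/2}\|_{\rm F}$ for independent $x,x'$. With $X_i=x_ix_i^\top$, it follows that
$$\|\alpha^\top X_1G_1X_2\cdots G_{k-1}X_k\beta\|_{q/2}\le L^{2k}\|\alpha\|_\Sigma\|\beta\|_\Sigma\prod_i\|\Sigma^{1/2}G_i\Sigma^{1/2}\|_{\rm F}. \tag{5.1}$$
To see this, split the $k+1$ scalar factors into two alternating groups. The factors within a group are independent, and Cauchy–Schwarz separates the groups. Replacing each $X_i$ by $\xi_i$ is an orthogonal projection in $L^2$, which we call centering.

### 5.1 Master lemmas

For a power series $\Psi$ in $H=S-\Sigma$, define
$$\mathcal U\Psi=\sum_{k=0}^m\frac1{(n)_k}\sum_{i_1<\dots<i_k}D^k\Psi\big|_{H=0}[\xi_{i_1},\dots,\xi_{i_k}]. \tag{5.2}$$
The summands are orthogonal.

**Lemma 1.** *For polynomials of degree at most $m$, (3.1) and (5.2) agree. There is a randomized statistic, computed from $2^m$ values of $\Psi$, whose mean given the data is $\mathcal U\Psi$ and whose variance is at most $(2e)^m\operatorname{Var}(\mathcal U\Psi)$.*

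Choose $\eta_0\in(0,c_0/2)$ so that $(1-c_0)c_0^2/(c_0-\eta_0)^2\le1-c_0/2$. For complex $z$ with $|z|\ge1-\eta_0$, call $R_\perp(z)$ *admissible*. Call $R(z)$ admissible if in addition $z$ is at least a fixed positive distance from $\lambda_1,\dots,\lambda_r$.

The next lemma is the main estimate. It gives geometric decay for every $\rho<1$, although a symmetrized kernel of order $k$ contains $k!$ terms.

**Lemma 2.** *Let Assumptions 1–3 hold and fix $J$. For admissible $G_j$, complex vectors $\alpha_j,\beta_j$ of norm at most one, and integers $k_j\ge1$,*
$$\Big\|\,\mathcal U\prod_{j=1}^J\alpha_j^\top H(G_jH)^{k_j-1}\beta_j\Big\|_2\le C\nu^Je^{-c(k_1+\dots+k_J)} .$$

An *elementary series* is an integral of series $\alpha^\top H(I-GH)^{-1}\beta$, with $\alpha,\beta,G$ as in Lemma 2, against a complex measure of total variation at most one. We write $\Psi=\mathcal O(\epsilon)$ if $\Psi=\sum_ic_i\Psi_i$, where $\Psi_i$ is a product of $d_i\ge0$ elementary series, the $d_i$ are bounded, and $\sum_i|c_i|\nu^{d_i}\lesssim\epsilon$. By the definition and Lemma 2,
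$$\mathcal O(\epsilon)\,\mathcal O(\epsilon')=\mathcal O(\epsilon\epsilon'),\qquad \Psi=\mathcal O(\epsilon)\ \Longrightarrow\ \|\mathcal U\Psi\|_2\lesssim\epsilon . \tag{5.3}$$

**Lemma 3.** *Let Assumption 1 hold, with $\|\Sigma\|\lesssim1$ and $\|\Sigma\|_{\rm F}^2\lesssim n$. Fix $K$. For $k\le K$, let $\phi_k$ be a sum of $O(1)$ forms $\alpha^\top H_1G_1\cdots G_{k-1}H_k\beta$, with real vectors and real symmetric matrices of bounded norm. Put $\Psi=\sum_{k\le K}\phi_k(H,\dots,H)$, $\ W=\sqrt n\,\mathcal U\Psi$ and $\sigma^2=\mathbb EW^2$. Then:*

*(i) $W^2$ is uniformly integrable, and $W\Rightarrow\mathcal N(0,\sigma_\infty^2)$ along any subsequence on which $\sigma\to\sigma_\infty$.*

*(ii) $W^2-n\,\mathcal U(\Psi^2)-\sigma^2\to0$ in probability.*

*(iii) For $k\ge2$, put $\varphi(x_1,\dots,x_k)=n^{-(k-1)/2}\phi_k(X_1,\dots,X_k)$. Then*
$$\frac{\mathbb E\,\phi_k^{\rm sym}(\xi_1,\dots,\xi_k)^2}{k!\,n^{k-1}}=\mathbb E\varphi^2+\mathbb E\big[\varphi(x_1,\dots,x_k)\varphi(x_k,\dots,x_1)\big]+o(1).$$

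Under Assumptions 1–3, $n|\mathcal U\Psi|^2$ is therefore uniformly integrable for elementary $\Psi$. For a single series, truncate the degree by Lemma 2, separate real and imaginary parts, and use (i). Jensen's inequality extends this to integrals.

### 5.2 Proof of Theorem 1

Call a series *negligible* if it is $\mathcal O(\nu^{r+4})$.

**1. Controlling the filter and the choice of $\tau$.** Take $\eta$ with $(1+\eta)^{-4r-3}\ge1-\eta_0$. Call a grid point $\tau\ge1-\eta_0$ good if none of $\lambda_1,\dots,\lambda_r$ lies in $[\tau/(1+\eta),\tau(1+\eta)^2]$. At most $4r$ grid points $\tau\ge1-\eta_0$ fail to be good.

For good $\tau$, the discs $\tau\mathbb D_0$ and $\tau\mathbb D_1$ contain the spectrum of $\Sigma$, and $R(z)$ is admissible on their boundaries. We use Cauchy's formula with
$$(z-\Sigma-H)^{-1}=R(z)+R(z)H(I-R(z)H)^{-1}R(z). \tag{5.4}$$
The trace of a spectral projector is locally constant, so
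$$t_0=\#\{k:\lambda_k>\tau\}+\mathcal O(pn^{-C_1}).$$

With probability $1-O(n^{-2})$, we have $\frac12\operatorname{tr}\Sigma\le\operatorname{tr}\widehat\Sigma\le n^2\operatorname{tr}\Sigma$. The upper bound is Markov's inequality. The lower bound is the exponential lower-tail bound for nonnegative variables, since $\mathbb E\|x\|^4\le L^4(\operatorname{tr}\Sigma)^2$. Only $O(\log n)$ good points are then relevant. By (5.3), $\mathcal Ut_0$ is within $1/4$ of the true count at all of them, with probability $1-o(1/n)$.

Let $\tau_*$ be the largest grid point strictly below $(1+\eta)^{-2}$. Good points above $\tau_*$ have count less than $r$. The points $\tau_*(1+\eta)^{-i}$, $0\le i\le4r$, are good and have count $r$. So with probability $1-o(1/n)$ the procedure selects one of these $4r+1$ deterministic points. We analyze each separately. The leading term found below is the same for all of them.

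Fix such a point, and write $\mathsf P(H)=\mathsf P_{\Sigma+H}$. By (5.4), replacing $f(S/\tau)$ with $\mathsf P(H)$ changes the coefficients of $\chi$ and $N$ by $\mathcal O(p^rn^{-C_1})$. This is negligible, so we make the replacement.

**2. Reduction to an $r\times r$ problem.** Define
$$M_0=U^\top\mathsf P(H)U,\qquad M_1=U^\top(\Sigma+H)\mathsf P(H)U,\qquad y_a=U^\top\mathsf P(H)a,$$
and define $y_b$ likewise. By (5.4), the entries of $M_0-I$, $M_1-\Lambda$, $y_a-U^\top a$ and $y_b-U^\top b$ are bounded multiples of elementary series. Write
$$M(z)=zM_0-M_1=z-\Lambda-E(z).$$
Expressing these matrices in an eigenbasis of $\Sigma+H$ gives
$$\chi(z)=\frac{\det M(z)}{\det M_0},\qquad N(z)=\frac{y_a^\top\operatorname{adj}M(z)\,y_b}{\det M_0}.$$
We replace $1/\det M_0$ by
$$\mathsf d=\sum_{i<J}(1-\det M_0)^i=1+\mathcal O(\nu).$$
This multiplies $\chi$ and $N$ by $1-(1-\det M_0)^J$. Their coefficients are $\mathcal O(p^r)$, so the change is negligible for a large fixed $J$.

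**3. Locating the root.** Let $\chi_0,N_0$ be the values at $H=0$, and let $w(z)=\prod_{k\le r,\,k\ne l}(z-\lambda_k)$. Expanding the determinants over subsets $I\subseteq\{1,\dots,r\}$ gives
$$\chi-\chi_0=\sum_Ic_I(z)\prod_{k\le r,\,k\notin I}(z-\lambda_k),\qquad N-N_0=\sum_{I\ne\emptyset}\tilde c_I(z)\prod_{k\le r,\,k\notin I}(z-\lambda_k).$$
The coefficients of the polynomial $c_I$ are bounded combinations of products of at least $|I|\vee1$ elementary series. For $\tilde c_I$ the number of factors is at least $(|I|-1)\vee1$.

Let $Y$ be the sum of $(\delta/\nu)^d|\mathcal U\Psi|$ over these $O(1)$ products $\Psi$, where $d$ is the number of factors. Add to $Y$ the term $\nu^{-r}|\mathcal U\Psi|$ for each negligible series discarded above. The terms with $d\ge2$ and the added terms have $L^2$ norm $o(\delta)$. Hence $(Y/\delta)^2$ is uniformly integrable.

On the boundary of the union of the discs $|z-\lambda_k|\le\Delta_l/4$, $k\le r$, we have $|\hat\chi/\chi_0-1|\lesssim Y$. Suppose $Y$ is below a small constant. By Rouché's theorem, each component of this union contains equally many roots of $\hat\chi$ and $\chi_0$. The disc around $\lambda_l$ is a separate component. Its unique root is real and equals $\hat\lambda$.

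On $|z-\lambda_l|\le\Delta_l/2$, the same expansions give
$$|\hat\chi-\chi_0|\lesssim Y\Delta_l|w(\lambda_l)|,\qquad |\hat N-N_0|\lesssim Y|w(\lambda_l)|,\qquad |N_0|\lesssim|w(\lambda_l)| .$$
Since $\theta=N_0(\lambda_l)/\chi_0'(\lambda_l)$, Cauchy's estimates yield
$$|\hat\lambda-\lambda_l|\lesssim Y\Delta_l=O_{\mathbb P}(\nu),\qquad |\hat\theta-\theta|\lesssim Y . \tag{5.5}$$
The second bound also holds when $Y$ is large, because $\hat\theta$ is truncated.

**4. The fine expansion.** Let $|z-\lambda_l|\le C'\nu$, with $C'$ fixed but arbitrary. In this step $j$ and $k$ range over $\{1,\dots,r\}\setminus\{l\}$, and $\delta_k=\nu/|\lambda_l-\lambda_k|$. Negligible terms remain $\mathcal O(\nu^5)$ after division by $w(z)$, so we omit them. Put
$$\Phi=\frac{\mathsf d\operatorname{adj}M(z)}{w(z)},\qquad \bar\chi=\frac{\chi(z)}{w(z)} .$$

Row $l$ of $M(z)$ is $\mathcal O(\nu)$. Row $k$ divided by $z-\lambda_k$ is the $k$-th coordinate vector plus $\mathcal O(\delta_k)$. Therefore
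$$\bar\chi=\mathcal O(\nu),\qquad \Phi_{ll}=1+\mathcal O(\delta),\qquad \chi'/w=\operatorname{tr}(\Phi M_0)=1+\mathcal O(\delta), \tag{5.6}$$
and every entry in row or column $k$ of $\Phi$ is $\mathcal O(\delta_k)$. Inserting these bounds into row $k$ of the identity $M\Phi=\bar\chi I$ improves them to
$$\Phi_{kl}=\frac{E_{kl}(\lambda_l)}{\lambda_l-\lambda_k}+\mathcal O(\delta_k\delta),\qquad \Phi_{kj}=\mathbf 1_{k=j}\frac{\bar\chi}{z-\lambda_k}+\mathcal O(\delta_k\delta_j).$$

Now $(N-\theta\chi')/w=\operatorname{tr}(\Phi V)$, where $V=y_by_a^\top-\theta M_0$. For all $i,i'\le r$,
$$V_{ii'}=b_ia_{i'}-\theta\mathbf 1_{i=i'}+\mathcal O\big(\nu(|b_i|+|a_{i'}|+|\theta|+\nu)\big).$$
In particular $V_{ll}$ has no constant term. We multiply out, using $\nu+\delta_k|a_k|\lesssim e_a$ and the same bound for $b$. This gives
$$\frac{N-\theta\chi'}{w}=Z_0+\gamma(z)\bar\chi+\mathcal O(\omega_2),\qquad \gamma(z)=\sum_k\frac{a_kb_k-\theta}{z-\lambda_k},$$
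where, with $\dot{\mathsf P}=\mathsf P(H)-\mathsf P(0)$,
$$Z_0=b_l\,u_l^\top\dot{\mathsf P}a+a_l\,u_l^\top\dot{\mathsf P}b-\theta\,u_l^\top\dot{\mathsf P}u_l+\sum_k\frac{a_kb_l+a_lb_k}{\lambda_l-\lambda_k}E_{kl}(\lambda_l).$$

To evaluate $Z_0$, let $\Pi(z)=H(I-R_\perp(z)H)^{-1}$. We have
$$H(I-RH)^{-1}=\Pi+\Pi(R-R_\perp)H(I-RH)^{-1}.$$
On the contour $\tau\,\partial\mathbb D_1$, the matrix $R-R_\perp$ has rank $r$ and bounded norm. So the last term contributes $\mathcal O(\nu^2)$ to each bilinear form of unit vectors. Taking residues in (5.4), up to errors $\mathcal O(\nu^2)$,
$$E_{kl}(\lambda_l)=u_k^\top\Pi(\lambda_k)u_l,$$
$$u_l^\top\dot{\mathsf P}a=u_l^\top\Pi(\lambda_l)R_\perp(\lambda_l)a+a_l\,u_l^\top\Pi'(\lambda_l)u_l+\sum_ka_k\frac{u_l^\top[\Pi(\lambda_l)-\Pi(\lambda_k)]u_k}{\lambda_l-\lambda_k}.$$
The terms containing $\Pi(\lambda_k)$ cancel in $Z_0$. The coefficients in $Z_0$ are $O(\omega/\nu)$, and $\nu\omega\le\omega_2$. We conclude that
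$$\frac{N-\theta\chi'}{w}=Z+\gamma(z)\bar\chi+\mathsf R(z),\qquad \mathsf R(z)=\mathcal O(\omega_2), \tag{5.7}$$
where
$$Z=h^\top\Pi(\lambda_l)u_l+\theta\,u_l^\top\Pi'(\lambda_l)u_l=\sum_{i\ge1}\psi_i(H,\dots,H).$$

**5. Risk and normality.** We have $\|h\|+|\theta|\lesssim\omega/\nu$. By Cauchy's formula for $\Pi'$, the series $Z$ is $O(\omega/\nu)$ times an elementary series. Lemma 2 and orthogonality give, for $k\le m$,
$$v_k\lesssim\omega^2e^{-ck},\qquad \mathbb E(\mathcal UZ)^2=s^2+o(\omega^2). \tag{5.8}$$

We may evaluate the bounds of Step 4 at the random point $\hat\lambda$. Indeed, suppose $\Psi(z)$ is holomorphic in $z$ and uniformly $\mathcal O(\epsilon)$ on $|z-\lambda_l|\le2C'\nu$. By Cauchy's formula, the supremum of $|\mathcal U\Psi|+\nu|\partial_z\mathcal U\Psi|$ over $|z-\lambda_l|\le C'\nu$ is $O(\epsilon)$ in $L^2$. By (5.5), $\hat\lambda$ lies in the smaller disc with probability close to one when $C'$ is large.

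Since $\hat\chi(\hat\lambda)=0$, (5.6) and (5.7) give
$$\hat\theta-\theta=\frac{\mathcal UZ+O_{\mathbb P}(\omega_2)}{1+O_{\mathbb P}(\delta)}=\mathcal UZ+O_{\mathbb P}(\omega_2). \tag{5.9}$$
This proves the first claim of (a). Inequality (3.2) follows from
$$\big|\sqrt{\hat\theta\vee0}-|a_l|\big|\le\min\big\{|\hat\theta-\theta|^{1/2},\ |\hat\theta-\theta|/|a_l|\big\},$$
by treating $|a_l|\le e_a$ and $|a_l|>e_a$ separately.

By (5.5) and the failure probability $o(1/n)$ in Step 1, $(\hat\theta-\theta)^2/\delta^2$ is uniformly integrable. So is $(\mathcal UZ)^2/\delta^2$. Hence (5.8) and (5.9) give $\mathbb E(\hat\theta-\theta)^2=s^2+o(\delta^2)$.

For the normal limit in (b), apply Lemma 3(i) to the terms of $\nu Z/\omega$ of degree at most $K$. Then let $K\to\infty$ using (5.8).

**6. The variance estimator.** Apply $\mathcal U$ to (5.7) and differentiate at $\hat\lambda$. At that point $|w'/w|\lesssim\delta/\nu$, and (5.6) gives $\hat\chi''/w=O_{\mathbb P}(\delta/\nu)$. Using $\hat\chi(\hat\lambda)=0$ and $\delta\omega\le\omega_2$, we obtain
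$$\hat\gamma=\gamma(\hat\lambda)+O_{\mathbb P}(\omega_2/\nu).$$
At $z=\hat\lambda$, (5.7) also gives the identity
$$\frac{\hat\chi'}w\,\ell=(Z-\mathcal UZ)+\mathsf R+(\gamma-\hat\gamma)\bar\chi-(\hat\theta-\theta)\Big(\frac{\chi'}w-1\Big)-(\hat\theta-\theta-\mathcal UZ).$$
Each of the last four terms is a random scalar times a series, and the product of their two sizes is $O_{\mathbb P}(\omega_2)$. Squaring and applying (5.3) yields
$$(1+o_{\mathbb P}(1))\,\hat s^2=(\mathcal UZ)^2-\mathcal U(Z^2)+O_{\mathbb P}(\omega\omega_2+\omega_2^2).$$
Lemma 2 with $J=1,2$ lets us truncate $Z$ at a fixed degree. Under the conditions of (b), Lemma 3(ii) then shows that the right side is $s^2+o_{\mathbb P}(\omega^2)$. This proves (b).

**7. Computation.** The procedure applies $\mathcal U$ to $O(\log n)$ counting polynomials, to the coefficients of $\chi$ and $N$, and to their pairwise products. At the values of $\tau$ for which we used them, these statistics have variance at most $n^{O(1)}$. Since $m=O(\log n)$, averaging $n^{O(1)}$ copies of the statistic in Lemma 1 approximates each to within $n^{-C}$ in $L^2$, for any fixed $C$. Such errors are absorbed with the negligible terms. This proves (c). ∎

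### 5.3 Proof of Theorem 2

Write $\theta(S)$ for the target as a function of the second-moment matrix.

**Lemma 4.** *Let Assumptions 1 and 2 hold, with $\|\Sigma\|_{\rm F}^2\lesssim n$ and $\varepsilon\to0$. Fix $k$. Uniformly over the pairs $(A,B)$ defining $\mathcal M(\varepsilon)$, with $S=\Sigma_Q$ and norms taken under $P$,*
$$\big\|D^k\theta(S)[A\xi_1A,\dots,A\xi_kA]-\psi_k^{\rm sym}(\xi_1,\dots,\xi_k)\big\|_2=o(\delta n^{k/2}).$$
*Even without (3.3), each entry of $D^k\Lambda(S)[A\xi_1A,\dots,A\xi_kA]$ has $L^2$ norm $O(n^{(k-1)/2})$.*

By (5.1), $\|\psi_k(\xi_1,\dots,\xi_k)\|_2\lesssim\delta n^{k/2}$. Hence $v:=v_1+\dots+v_K\lesssim\delta^2$. Let $\tilde\theta$ be an estimator with maximal risk $\mathcal R$. We may assume that $|\tilde\theta|\le1$ and $\mathcal R\lesssim\delta^2$. Shrinking the neighborhood, we may also assume $\varepsilon\le n^{-1/(4K)}$.

**1. A higher-order information inequality.** Fix $A$, to be chosen in Step 3. Let $\mathcal B$ be the set of $B$ for which $(A,B)$ defines a law in $\mathcal M(\varepsilon)$. The likelihood ratio of $P_B^n$ to $P^n$ is $\prod_i(1+\langle B,\xi_i\rangle)$. The second moment of $P_B$ is $\Sigma_B=\Sigma+\mathbb E[\langle B,\xi\rangle\xi]$. Define the bias
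$$F(B)=\mathbb E_B\tilde\theta-\theta(A\Sigma_BA).$$

For a $k$-linear form $\phi$, let $\phi(\nabla)$ be the differential operator obtained by putting the gradient in $B$ into every argument. Differentiating the likelihood gives
$$\phi(\nabla)\,\mathbb E_B\tilde\theta=\mathbb E_B\Big[\tilde\theta\sum_{i_1,\dots,i_k\text{ distinct}}\frac{\phi(\xi_{i_1},\dots,\xi_{i_k})}{\prod_j(1+\langle B,\xi_{i_j}\rangle)}\Big].$$
Under $P_B$, each summand has mean zero in each variable. So the sums for different $k$ are orthogonal. The sum of order $k$ has variance at most $(1-\varepsilon)^{-k}\binom nk\|\phi^{\rm sym}(\xi_1,\dots,\xi_k)\|_2^2$. The chain rule gives
$$\phi(\nabla)\,\theta(A\Sigma_BA)=\mathbb E\big[\phi(\xi_1,\dots,\xi_k)\,D^k\theta(A\Sigma_BA)[A\xi_1A,\dots,A\xi_kA]\big].$$
Let $\mathcal D=\sum_{k\le K}n^{-k}\psi_k(\nabla)$. Cauchy–Schwarz and Lemma 4 give, uniformly over $B\in\mathcal B$,
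$$v+\mathcal DF(B)-o(\delta^2)\le(1+o(1))\sqrt{\mathcal Rv}. \tag{5.10}$$
To prove (a), it suffices to find $B\in\mathcal B$ with $\mathcal DF(B)\ge-o(\delta^2)$.

A *chain* of length $k$ is a form
$$\mathfrak c=\alpha^\top H_1\Gamma_1\cdots\Gamma_{k-1}H_k\beta,\qquad \Gamma_j\in\{R_\perp(\lambda_l)/n,\ R_\perp(\lambda_l)^2/n\}.$$
By (5.1), $\|\mathfrak c(\xi_1,\dots,\xi_k)\|_2\lesssim n^{-(k-1)/2}\|\alpha\|_\Sigma\|\beta\|_\Sigma$. The formulas above then give, on $\mathcal B$ and for chains of bounded length,
$$|F|\lesssim\delta,\qquad |\mathfrak c(\nabla)F|\lesssim\delta\sqrt n\,\|\alpha\|_\Sigma\|\beta\|_\Sigma . \tag{5.11}$$
The operator $\mathcal D$ is a combination of $O(1)$ chains with unit end vectors and coefficients $O(\delta/\sqrt n)$. We construct a random $B$ under which each of these $\mathfrak c(\nabla)F$ has mean $o(\delta\sqrt n)$.

**2. A random perturbation for one chain.** Let $t=c_1\varepsilon$, with $c_1$ a small constant. For $1\le j<k$, take independent vectors $g_j,g_j'\sim\mathcal N(0,\Gamma_j)$. For an angle $\varphi$, put
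$$(g_0,g_0')=(\alpha\cos\varphi,\ \alpha\sin\varphi),\qquad (g_k,g_k')=(\beta,0),$$
$$B_{\mathfrak c}=\frac t2\sum_{j=1}^k\Big[(g_{j-1}+g_j)(g_{j-1}+g_j)^\top+(g_{j-1}'+g_j')(g_{j-1}'+g_j')^\top\Big]\succeq0 .$$
Let $B=\sum_{\mathfrak c}B_{\mathfrak c}$, summed over the chains of $\mathcal D$. Each chain has its own angle and its own independent Gaussian vectors.

We claim that for any smooth $\Psi$ with bounded derivatives,
$$-\frac{\partial}{\partial\varphi}\mathbb E\Psi(B)=t^k\sin\varphi\;\mathbb E\big[\mathfrak c(\nabla)\Psi(B)\big]+t^{k+1}\sum_{\mathfrak c'}\mathbb E\big[\mathfrak c'(\nabla)\Psi(B)\big]. \tag{5.12}$$
The last sum has $O(1)$ chains of length $k+1$. Their right end is $\beta$, and their left end is one of the $g_j'$.

To prove this, note that rotating all pairs $(g_j,g_j')$ by a common angle preserves $B_{\mathfrak c}$. It also preserves the law of the Gaussian pairs. So decreasing $\varphi$ has the same effect on the expectation as rotating $(g_k,g'_k)$ forward. The left side of (5.12) therefore equals $t\,\mathbb E[g_{k-1}'^\top\nabla\Psi(B)\beta]$.

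For $1\le j<k$ and a vector-valued function $G$ of $B$, Gaussian integration by parts gives
$$\mathbb E\big[g_j'^\top G(B)\big]=t\,\mathbb E\big[(g_{j-1}'+2g_j'+g_{j+1}')^\top\nabla\,\Gamma_jG(B)\big].$$
Apply this $k-1$ times. The index moves by at most one each time, and terms that reach index $k$ vanish. Only the strictly descending sequence reaches index $0$, and it gives the first term of (5.12). One more integration by parts in every other term gives the remainder.

**3. Keeping the perturbation in the neighborhood.** Let $M\to\infty$ slowly enough that $M\le\delta^{-1/4}$ and $M\nu\le t^K$. Restrict the angle of a chain of length $k$ to the interval $[\pi/2,\ \pi/2+M\nu/t^k]$.

We have $\operatorname{tr}(\Sigma\Gamma_j)\lesssim1$ and $\|\Gamma_j\|\lesssim1/n$. By Gaussian concentration, outside an event of probability $O(e^{-cn})$, all $\|g_j\|_\Sigma$ and $\|g_j'\|_\Sigma$ are bounded and $\operatorname{tr}(B\Sigma)<C_2t$.

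Let $\zeta:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$\mathcal J(\Theta,B)=\zeta\Big(\frac{\operatorname{tr}(B\Sigma)}{C_2t}\Big)\big(\Lambda(A\Sigma_BA)-\Lambda\big).$$
Where the cutoff is nonzero,
$$\Lambda(A\Sigma_BA)-\Lambda=\Theta\Lambda+\Lambda\Theta+O(t+\|\Theta\|^2).$$
The map $\Theta\mapsto\Theta\Lambda+\Lambda\Theta$ has a bounded inverse. By Brouwer's theorem, there is a deterministic $\Theta$ with $\|\Theta\|\le C_3t$ such that $\mathbb E\mathcal J=0$ when all angles equal $\pi/2$. This fixes $A$. Take $c_1$ small enough that $C_3t\le\varepsilon$ and $2C_2t\le\varepsilon$.

We will apply (5.12) to $\mathcal J$ and to
$$\tilde F(B)=\zeta\Big(\frac{\operatorname{tr}(B\Sigma)}{C_2t}\Big)\,\zeta\Big(\frac{2\|\Lambda(A\Sigma_BA)-\Lambda\|_{\rm F}^2}{\delta\Delta_l^2}\Big)F(B).$$
On the positive semidefinite cone, $\tilde F$ vanishes outside $\mathcal B$. On that cone the partial derivatives of $\mathcal J$ and $\tilde F$ of any fixed order are at most $n^{O(1)}$. Thus events of superpolynomially small probability contribute negligibly to the expectations below.

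The second part of Lemma 4 gives $\|\mathfrak c(\nabla)\Lambda(A\Sigma_BA)\|\lesssim\|\alpha\|_\Sigma\|\beta\|_\Sigma$. By (5.12), $\|\partial_\varphi\mathbb E\mathcal J\|\lesssim t^k$. Hence $\|\mathbb E\mathcal J\|\lesssim M\nu$ for all allowed angles.

Next, $\mathcal J$ is $O(t\nu)$-Lipschitz in the underlying standard Gaussian variables. Indeed, where its cutoff is nonzero, the vectors $g_{j-1}+g_j$ and $g'_{j-1}+g'_j$ have bounded $\Sigma$-norm. So the derivatives of $\Sigma_B$ and $\operatorname{tr}(B\Sigma)$ in a unit direction are $O(t\nu)$, while $\|\Lambda(A\Sigma_BA)-\Lambda\|\lesssim t$.

Gaussian concentration now gives
$$\|\mathcal J\|\lesssim M\nu=o(\sqrt\delta\,\Delta_l)$$
outside an event of probability $O(e^{-c/t^2})$. This probability is superpolynomially small. Off the two exceptional events, $B\in\mathcal B$ and $\tilde F=F$ near $B$.

**4. Completing the lower bound.** Draw the angles independently, with density proportional to $\sin\varphi$ on their intervals. Integrate (5.12) for $\Psi=\tilde F$ over the angle of $\mathfrak c$, and average over the other angles. By (5.11), the left side integrates to $O(\delta)$. Therefore
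$$\big|\mathbb E\,\mathfrak c(\nabla)\tilde F(B)\big|\lesssim\frac{\delta}{M\nu}+t\delta\sqrt n=o(\delta\sqrt n).$$
Thus $\mathbb E\,\mathcal D\tilde F(B)=o(\delta^2)$, and some $B\in\mathcal B$ has $\mathcal DF(B)\ge-o(\delta^2)$. Part (a) follows from (5.10).

**5. The matching upper bound.** Under the conditions of (b), part (a) holds for every $K$. With (5.8), this gives $\mathcal R(\varepsilon)\ge s^2-o(\delta^2)$. It remains to bound the risk of $\hat\theta$ along an arbitrary sequence $Q\in\mathcal M(\varepsilon)$.

We first check the assumptions for $Q$. We have $\|x^\top Bx\|_{q/2}\le L^2\varepsilon$, so
$$(1-\varepsilon)\Sigma\preceq\Sigma_B\preceq(1+C\varepsilon)\Sigma .$$
By Hölder's inequality, $Q$ satisfies Assumption 1 with exponent $q-2>4$. Assumption 2 holds with $(c_0/2,2\kappa)$, and (3.3) gives $\delta(Q)/\delta\to1$.

For Assumption 3, let $d=dP_B/dP$, so that $\|d-1\|_1\to0$. The operator for $Q$ is unitarily equivalent to the operator on $L^2(P)$ with kernel
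$$\sqrt{d(x)d(x')}\,(x^\top Gx')^2/n,\qquad\text{where }\|G-R_\perp(1)\|=O(\varepsilon).$$
This kernel differs from that of $T_1$ by $o(1)$ in probability. The squares of both kernels are uniformly integrable, by the moment bounds under $P_B$ and $P$. So the difference tends to zero in Hilbert–Schmidt norm, and Assumption 3 holds with $c_0/2$.

Theorem 1 now gives risk $s^2(Q)+o(\delta^2)$. By (5.8), it suffices to prove $v_k(Q)=v_k+o(\delta^2)$ for fixed $k$. Consider the kernel
$$\delta^{-1}n^{-k/2}D^k\theta(\Sigma_Q)[AX_1A,\dots,AX_kA].$$
By (5.1) and (A.3), it is bounded in $L^{(q-2)/2}$ under both $P^k$ and $P_B^k$. By Lemma 4, its squared norm after centering under $P$ is $k!\,v_k/\delta^2+o(1)$. By Lemma 4 with $Q$ as the base law, the corresponding quantity under $P_B$ is $k!\,v_k(Q)/\delta^2+o(1)$.

Each squared norm is a fixed linear combination of expectations of products of two copies of the kernel. These products are uniformly integrable, and the total variation distance between $P_B$ and $P$ tends to zero. The two quantities therefore differ by $o(1)$. ∎

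### 5.4 Proof of Corollary 1

Let $\alpha=\Delta_lh^\top x$, $\beta=u_l^\top x$ and $T=T_{\lambda_l}$. By (A.1), $T$ is positive semidefinite. Since $\theta\Delta_l\to0$, Lemma 3(iii) gives, for fixed $k\ge2$,
$$n\Delta_l^2v_k=\langle\alpha^2,T^{k-1}\beta^2\rangle+\langle\alpha\beta,T^{k-1}\alpha\beta\rangle+o(1)\ge\langle\alpha^2,T^{k-1}\beta^2\rangle+o(1).$$

Let $\mathcal E=\{|\alpha|\ge c,\ |\beta|\ge c\}$. Its complement has arbitrarily small probability when the constant $c$ is small. The kernel of $T$ is bounded in $L^{q/2}$, and $q/2>2$. So we can fix $c$ such that $T_{\mathcal E}=\mathbf 1_{\mathcal E}T\mathbf 1_{\mathcal E}$ has norm at least $1+c_0/2$.

The kernel of $T_{\mathcal E}$ is nonnegative, so it has a top eigenfunction $\varphi\ge0$ with $\|\varphi\|_2=1$. The eigenvalue equation bounds $\|\varphi\|_{q/2}$. By interpolation, $\mathbb E\varphi\ge c'$ for a constant $c'>0$. Hence
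$$\langle\alpha^2,T^{k-1}\beta^2\rangle\ge c^4\langle\mathbf 1,T_{\mathcal E}^{k-1}\mathbf 1\rangle\ge c^4c'^2(1+c_0/2)^{k-1}.$$
Apply Theorem 2(a) with $K=k$ arbitrarily large. ∎

## 6 Discussion

For a bounded number of leading components, the Gaussian assumption can be replaced by a moment condition, with no loss in the rate or in the admissible eigen-gap. The distribution enters through the threshold $\rho$ and the variance $s^2$.

Several restrictions remain. We keep $r$ and $\kappa$ bounded and require a constant relative separation between $\lambda_r$ and $\lambda_{r+1}$. The guarantees are asymptotic, and the polynomial running time has a large exponent. Theorem 2 identifies the constant only when $s\asymp\delta$. Its lower bound allows small changes in the shape of the distribution, so a structural model may permit a smaller risk. Finally, Corollary 1 does not determine the optimal rate when $\rho>1$.

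## Appendix A: Proofs of the lemmas

### A.1 Proof of Lemma 1

There is a unique symmetric multi-affine function $\mathfrak b$ of $m$ matrices with $\mathfrak b(S,\dots,S)=\Psi(S)$. Taylor's formula and polarization give two expressions for it:
$$\mathfrak b(S_1,\dots,S_m)=\sum_{I}\frac{(m-|I|)!}{m!}D^{|I|}\Psi(\Sigma)\big[(S_j-\Sigma)_{j\in I}\big]=\frac1{m!}\sum_{I\ne\emptyset}(-1)^{m-|I|}|I|^m\,\Psi\Big(\frac1{|I|}\sum_{j\in I}S_j\Big).$$
Here $I$ ranges over subsets of $\{1,\dots,m\}$. Let $S_1,\dots,S_m$ be the sample second moments of random disjoint blocks of size $n_0=\lfloor n/m\rfloor$. Averaging over the blocks turns the first expression into (5.2) and the second into (3.1).

The part of $\mathfrak b$ of order $k$ averages $\binom mkn_0^k$ orthogonal, identically distributed terms. The corresponding part of (5.2) averages $\binom nk$ of them. The ratio of the variances is at most $(2m)^k/(m)_k\le(2e)^m$. ∎

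### A.2 Proof of Lemma 2

**The operator of an admissible matrix.** Let $G=\sum_j\gamma_ju_ju_j^\top$, and let $T_G$ have kernel $|x^\top Gx'|^2/n$. For real $\varphi$,
$$\langle\varphi,T_G\varphi\rangle=\frac1n\sum_{j,k}\operatorname{Re}(\gamma_j\bar\gamma_k)\,\big(\mathbb E[\varphi(x)(u_j^\top x)(u_k^\top x)]\big)^2 . \tag{A.1}$$
For $|z|\ge1-\eta_0$ and $j>r$, we have $|z-\lambda_j|^{-1}\le\frac{c_0}{c_0-\eta_0}(1-\lambda_j)^{-1}$. Comparing (A.1) term by term gives $\|T_{R_\perp(z)}\|\le1-c_0/2$.

For $G=R(z)$, use the pointwise inequality
$$|x^\top Rx'|^2\le(1+\epsilon)|x^\top R_\perp x'|^2+(1+\epsilon^{-1})|x^\top(R-R_\perp)x'|^2$$
with a small constant $\epsilon$. The last kernel has $L^2$ norm $O(1)$, since $R-R_\perp$ has rank $r$ and bounded norm. So every admissible $G$ satisfies $\|G\|\lesssim1$ and $\|T_G\|\le1-c_0/4$ for large $n$.

**An adapted norm.** Put $\rho_1=1-c_0/8$ and $\varphi=\sum_{j\ge0}(T_G/\rho_1)^j\mathbf 1$. Then $\varphi\ge1$, $\|\varphi\|_2\lesssim1$ and $T_G\varphi\le\rho_1\varphi$. Define
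$$W=\mathbb E[\varphi(x)xx^\top],\qquad \Omega=G^*WG .$$
We have $\Sigma\preceq W\preceq C\Sigma$ and $x^\top\Omega x=n(T_G\varphi)(x)\le n\rho_1\varphi(x)$.

**Adding one sample.** Let $v$ be a symmetric $\mathbb C^p$-valued function of $i$ samples. Define
$$v^+(x_1,\dots,x_{i+1})=\sum_{j=1}^{i+1}Gx_jx_j^\top v(x_{-j}),$$
where $x_{-j}$ omits $x_j$. Expand $\mathbb E\|v^+\|_W^2$. Each of the $i+1$ diagonal terms is at most
$$n\rho_1\,\mathbb E\big[\varphi(x)|x^\top v|^2\big]=n\rho_1\,\mathbb E\|v\|_W^2 .$$

For each of the $i(i+1)$ other terms, condition on all samples except the two distinguished ones, $x$ and $x'$. Put $w(x)=\|\Omega x\|_\Sigma$. Almost surely, $x^\top\Omega x'=0$ whenever $w(x)w(x')=0$. The weighted arithmetic–geometric mean inequality and symmetry give
$$\mathbb E\big[|x^\top v(x')|\,|x^\top\Omega x'|\,|x'^\top v(x)|\big]\le\mathbb E\Big[|x^\top\Omega x'|\,|x^\top v(x')|^2\,\frac{w(x)}{w(x')}\Big].$$
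Integrate over $x$ using Hölder's inequality with exponents $(4,2,4)$. The first factor contributes $Lw(x')$, which cancels the denominator. The result is at most
$$L^4\|\Sigma^{1/2}\Omega\Sigma^{1/2}\|_{\rm F}\,\mathbb E\|v\|_\Sigma^2\lesssim\sqrt n\,\mathbb E\|v\|_W^2 .$$
Therefore
$$\frac{\mathbb E\|v^+\|_W^2}{(i+1)!\,n^{i+1}}\le\Big(\rho_1+\frac{Ci}{\sqrt n}\Big)\frac{\mathbb E\|v\|_W^2}{i!\,n^i}. \tag{A.2}$$
For $i\le m$ and large $n$, the factor in parentheses is at most $\rho_2=1-c_0/16$.

Now replace $G$ by the row vector $\alpha^\top$ in the definition of $v^+$. The triangle inequality gives $\mathbb E|v^+|^2\lesssim(i+1)^2\,\mathbb E\|v\|_\Sigma^2$. So this step satisfies (A.2) with the factor $C(i+1)/n$.

**Building the product.** Let $\Psi$ be the product in the lemma and $k=\sum_jk_j$. If $k>m$, then $\mathcal U\Psi=0$. Otherwise, start from the scalar function $1$. For each $j$, multiply the current scalar function by $\beta_j$, take $k_j-1$ steps with $G_j$, and take one step with $\alpha_j^\top$. The result is $D^k\Psi[X_1,\dots,X_k]$. Hence
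$$\frac{\mathbb E|D^k\Psi[X_1,\dots,X_k]|^2}{k!\,n^k}\le\Big(\frac{Ck}n\Big)^J\rho_2^{\,k-J}.$$
Centering does not increase this norm. Finally,
$$\|\mathcal U\Psi\|_2^2=\frac{\mathbb E|D^k\Psi[\xi_1,\dots,\xi_k]|^2}{k!\,(n)_k},$$
and $n^k/(n)_k\le2$. The lemma follows. ∎

### A.3 Proof of Lemma 3

The kernel $\varphi_k=n^{-(k-1)/2}\phi_k(X_1,\dots,X_k)$ is a sum of $O(1)$ products
$$g(x_1)\,\mathsf k_1(x_1,x_2)\cdots\mathsf k_{k-1}(x_{k-1},x_k)\,\tilde g(x_k),\qquad \mathsf k_i(x,x')=x^\top G_ix'/\sqrt n .$$
All factors are bounded in $L^q$. Each *edge* $\mathsf k_i$ has operator norm $O(\nu)$ on $L^2(P)$.

Let $\varphi_k^\circ$ be the centered kernel. Up to deterministic factors $1+o(1)$,
$$W=\sum_{k\le K}n^{-k/2}\sum_{i_1,\dots,i_k\text{ distinct}}\varphi_k^\circ(x_{i_1},\dots,x_{i_k}).$$
Up to such factors, $W_2=n\,\mathcal U(\Psi^2)$ is the expansion of $W^2$ restricted to pairs of disjoint index tuples.

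**Reduction to bounded factors.** Define the cut norm
$$\|\mathsf k\|_\square=\sup_{|g|,|\tilde g|\le1}\big|\mathbb E\,g(x)\mathsf k(x,x')\tilde g(x')\big| .$$
We use the weak regularity lemma (Frieze and Kannan, 1999; Lovász and Szegedy, 2007). It states that if $|\mathsf k|\le1$ and $\epsilon>0$, then some measurable partition $\mathcal Q$ into at most $2^{O(1/\epsilon^2)}$ cells satisfies $\|\mathsf k-\mathbb E[\mathsf k\mid\mathcal Q\otimes\mathcal Q]\|_\square\le\epsilon$.

Fix $M$, and let $\mathsf k^M$ be an edge truncated to $[-M,M]$. There is a partition with at most $\sqrt n$ cells such that
$$\tilde{\mathsf k}=\mathsf k^M-\mathbb E[\mathsf k^M\mid\mathcal Q\otimes\mathcal Q]$$
has cut norm $o(1)$. The kernel $\mathbb E[\mathsf k\mid\mathcal Q\otimes\mathcal Q]$ has rank at most $\sqrt n$ and operator norm $O(\nu)$. It therefore tends to zero in $L^2$, and in $L^4$ by interpolation. Thus
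$$\|\mathsf k-\tilde{\mathsf k}\|_4\lesssim M^{1-q/4}+o(1).$$

Replace each edge by $\tilde{\mathsf k}$, and truncate the end factors at $M$. By the argument for (5.1), each $\varphi_k$ changes by $O(M^{1-q/4})+o(1)$ in $L^2$. By orthogonality, so do $W$ and $W_2$. Since $M$ is arbitrary, we may assume that all factors are bounded and all edges have cut norm $o(1)$.

**Counting moments.** Consider the expectation of a product of such factors in which some pair of variables is joined by exactly one edge. Conditioning on all other variables bounds it by a constant times the cut norm of that edge. So it is $o(1)$.

In particular, for $k\ge2$, integrating one variable out of $\varphi_k$ gives a function of $L^2$ norm $o(1)$. Hence $\|\varphi_k-\varphi_k^\circ\|_2\to0$ for $k\ge2$.

Expand $\mathbb EW^j$ as a sum over $j$ index tuples. By centering, every index must lie in at least two tuples. Patterns in which some index lies in three or more tuples have too few free indices, and contribute $o(1)$. So we may assume that every index lies in exactly two tuples. In these patterns we may replace $\varphi^\circ_k$ by $\varphi_k$ for $k\ge2$, and discard all patterns with an edge that occurs only once.

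Each tuple of length at least two is a path, and every edge of it now lies in a second path. Consecutive edges share a vertex, which lies in only two tuples. So all edges of the path lie in the same second path, and by symmetry the two paths coincide up to reversal. The tuples of length one must then pair among themselves.

Thus the $j$ tuples form pairs, and different pairs have disjoint indices. Consequently
$$\mathbb EW^j=(j-1)!!\,\sigma^j+o(1)\quad(j\text{ even}),\qquad \mathbb EW^j=o(1)\quad(j\text{ odd}).$$
This proves (i). The case $j=2$ proves (iii).

The same count applies to $W_2$, except that its two tuples cannot be paired with each other. Hence $\mathbb EW_2=0$, and both $\mathbb EW_2^2$ and $\mathbb E[W^2W_2]$ equal $2\sigma^4+o(1)$. It follows that $\mathbb E(W^2-W_2-\sigma^2)^2\to0$, which proves (ii). ∎

### A.4 Proof of Lemma 4

Assumption 1 gives $\|S-\Sigma\|\lesssim\varepsilon$. The leading $r$ eigenvalues are separated from the rest by a constant, so $\|U_S-U\|\lesssim\varepsilon$. On the circle $|z-\lambda_l|=\Delta_l/2$, it follows that
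$$R_S(z):=(z-S)^{-1}=U_S\big(z-\Lambda(S)\big)^{-1}U_S^\top+R_\perp(z)+O(\varepsilon).$$
By (3.3), this circle encloses only the $l$-th eigenvalue of $S$, and $\|R_S-R\|=o(1/\Delta_l)$ on it. Differentiating the contour formula for the projector gives
$$D^k\theta(S)[H_1,\dots,H_k]=\sum_{\pi}\oint a^\top R_SH_{\pi(1)}R_S\cdots H_{\pi(k)}R_Sb\,dz, \tag{A.3}$$
where $\pi$ ranges over permutations.

Set $H_i=A\xi_iA$. Each interior factor $AR_SA$ differs from $R_\perp$ by a matrix of norm $O(\varepsilon)$ plus a matrix of rank $r$ and norm $O(1/\Delta_l)$. Since $1/\Delta_l=o(\sqrt n)$,
$$\|\Sigma^{1/2}(AR_SA-R_\perp)\Sigma^{1/2}\|_{\rm F}=o(\sqrt n).$$
The end vectors $AR_Sa$ and $AR_Sb$ differ from $Ra$ and $Rb$ by $o(1/\Delta_l)$. The contour has length $O(\Delta_l)$. By (5.1), making all these replacements changes (A.3) in $L^2$ by
$$o\big(n^{(k-1)/2}/\Delta_l\big)=o(\delta n^{k/2}).$$

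What remains is the symmetrization of $\oint a^\top R(z)\Pi_k(z)R(z)b\,dz$. With $R_0=\sum_{j\ne l}u_ju_j^\top/(\lambda_l-\lambda_j)$, the residue at $\lambda_l$ is
$$b_l\,a^\top R_0\Pi_k(\lambda_l)u_l+a_l\,u_l^\top\Pi_k(\lambda_l)R_0b+\theta\,u_l^\top\Pi_k'(\lambda_l)u_l .$$
Transposition reverses the order of the arguments, so the symmetrization of this residue is $\psi_k^{\rm sym}$. This proves the first claim.

For the second claim, write $\Lambda(S)=M_0^{-1/2}M_1M_0^{-1/2}$, where $M_0=U^\top\mathsf P_SU$ and $M_1=U^\top S\mathsf P_SU$. These two matrices are integrals of $R_S$ over a contour at a constant distance from the spectrum. By (5.1), their derivatives of order $j$ in the directions $A\xi_iA$ have $L^2$ norm $O(n^{(j-1)/2})$. The chain rule expresses $D^k\Lambda$ as a bounded combination of products of such derivatives, taken over disjoint sets of samples. By independence, each product has $L^2$ norm $O(n^{(k-1)/2})$. ∎
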